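\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Rho}{\mathsf{P}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\title{A Ferrand--Obata Theorem for Quaternionic Manifolds\\ of Dimension Eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed quaternionic manifold of real dimension eight is flat unless its full automorphism group preserves a smooth volume density. This is a Ferrand--Obata type theorem for a parabolic geometry of real rank two, with no hypothesis on fixed points, on the fundamental group, or on the connectedness of the automorphism group. The statement fails in every higher dimension, so the Lichnerowicz problem for quaternionic structures is settled. The proof shows that a noncompact automorphism group forces a non-flat structure either to be locally symmetric or to have holonomy fixing a point of $\HP^2$, and then analyzes the foliation determined by that point.
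\end{abstract}

\section{Introduction}

If the conformal group of a closed Riemannian manifold preserves no metric in the conformal class, then the manifold is conformally a round sphere. This was conjectured by Lichnerowicz and proved by Ferrand \cite{Ferrand} and Obata \cite{Obata}, and Frances \cite{Frances07} extended it to all regular parabolic geometries of real rank one. A group of automorphisms is called \emph{essential} if it preserves no scale \cite{Alt}. For the structures considered here, a scale is a smooth positive density. In higher rank, following D'Ambra and Gromov \cite{DG}, the Lichnerowicz problem asks whether a closed manifold with essential automorphism group must be flat.

In real rank at least three, the answer is no. The first counterexamples were conformal \cite{Frances15} and CR \cite{CCM}, and Erickson \cite{EricksonRank} and Aldape \cite{Aldape} produced them for every nonrigid simple model. Real rank two is therefore the deciding case. Most of the work on it concerns Lorentzian conformal structures, where there are positive results for real-analytic metrics in dimension three \cite{FM} or with finite fundamental group \cite{MP}, local results \cite{DFMPZ}, and results under homogeneity assumptions \cite{LMZ}.

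For quaternionic structures, the known rigidity theorems assume a special kind of symmetry. An automorphism has a \emph{higher-order fixed point} if its derivative at some fixed point is the identity. Building on the local results of \cite{CapMelnick,MelnickNeusser}, Erickson \cite[Theorem B]{Erickson} proved that a closed almost quaternionic manifold with a nontrivial automorphism of this kind is $\HP^m$. An essential group, however, is not assumed to fix any point, and it may be discrete. What can be said when we know only that the group is essential?

We answer this for quaternionic manifolds, that is, in the torsion-free case. The model for real dimension $4m$ has real rank $m$, so rank two means dimension eight. All manifolds below are connected.

\begin{mainthm}\label{thmA}
Let $M$ be a closed quaternionic manifold of real dimension $8$. If the automorphism group of $M$ preserves no smooth positive density, then $M$ is flat, that is, locally isomorphic to $\HP^2$. If in addition $\pi_1(M)$ is finite, then $M$ is isomorphic to $\HP^2$.
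\end{mainthm}

Flatness is the right conclusion in general: the flow of $\operatorname{diag}(1,e^t)$ on the Hopf manifold $(\HH^2\setminus\{0\})/2^{\mathbb Z}$ is essential. The proof of Theorem~\ref{thmA} also gives information about all noncompact automorphism groups.

\begin{mainthm}\label{thmB}
Let $M$ be a closed, non-flat quaternionic manifold of real dimension $8$ whose automorphism group is noncompact. Then either this group preserves a locally symmetric quaternionic connection, or the holonomy of the canonical Cartan connection fixes a point of $\HP^2$ and $M$ carries an invariant Riemannian foliation by $4$-dimensional quaternionic submanifolds.
\end{mainthm}

The dimension in Theorem~\ref{thmA} cannot be increased. This is to be expected from \cite{Aldape,EricksonRank}. Since we need torsion-free examples, we give a short construction, which applies the Hopf quotient of \cite{Frances15} to a polynomial model of the kind studied in \cite{KWZ}.

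\begin{mainthm}\label{thmC}
For each $m\geq3$, there is a nowhere flat quaternionic structure on $S^1\times S^{4m-1}$ with an essential one-parameter group of automorphisms.
\end{mainthm}

We do not classify the flat manifolds with essential group, and our arguments do not cover structures with torsion or Lorentzian conformal structures. They use two features of quaternionic geometry: the structures are automatically real-analytic, and the noncommutativity of $\HH$ makes certain symmetric tensors vanish. The second is familiar from Gray's theorem on quaternionic submanifolds \cite{Gray}.

Several ideas are adapted from elsewhere. Recurrence produces isotropy as in \cite{Gromov,Zimmer}, and the most contracted directions are used as in \cite{Zeghib}. The alternative between scalar invariants and a shear-free foliation is modelled on \cite{PPCM}. Lemma~\ref{dichotomy} is related to the treatment of transversely conformal foliations in \cite{FT}, and the use of incomplete rays goes back to Fried \cite{Fried}.

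After fixing notation in Section~\ref{prelim}, we show in Section~\ref{tools} that a noncompact automorphism group yields either an invariant scale or a parallel line in the tractor bundle. Section~\ref{line} treats geometries with such a line, and Section~\ref{applications} proves the three theorems.

\section{Preliminaries}\label{prelim}

We refer to \cite{BE,CS,Salamon} for the background summarized here. Until Section~\ref{proofC}, $M$ is a closed, non-flat quaternionic manifold of dimension $8$. Modules are right $\HH$-modules, a \emph{line} is a module of rank one, and $\Hom$ denotes $\HH$-linear maps.

\subsection{The Cartan geometry and its tractors}

A quaternionic structure is a subbundle of $\operatorname{End}(TM)$ that is locally spanned by complex structures $I$, $J$, $IJ=-JI$ and is preserved by some torsion-free connection. Such connections are called \emph{quaternionic}. The structure determines a normal, torsion-free Cartan geometry of type $(\mathrm{PGL}_3\HH,P)$. Since $M$ is a family of real lines in its twistor space, which is a complex manifold \cite{PP,Salamon}, it has a canonical real-analytic structure for which this Cartan geometry is analytic.

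We use the standard tractor bundle $\T$, a bundle of rank three modules with an $\mathrm{SL}_3\HH$-connection. It is defined up to a sign that will play no role. It contains a line subbundle $X$, and differentiating sections of $X$ identifies $TM$ with $\Hom(X,\T/X)$.

Complements $E$ to $X$ in $\T$ correspond to quaternionic connections $\nabla$, through
\[
\nabla^\T_a(x,e)=(\nabla_ax+\Rho_ae,\ \nabla_ae+ax),\qquad a\in TM=\Hom(X,E).
\]
Here $\Rho$ is the Rho tensor. Replacing $E$ by the graph of $\Upsilon\in\Hom(E,X)$ changes $\nabla_a$ by $\pm a\Upsilon$ on $\T/X$, and by $b\mapsto\pm(a\Upsilon b+b\Upsilon a)$ on $TM$. Each positive density is parallel for a unique quaternionic connection, whose Ricci tensor is symmetric.

The tractor curvature $\Omega$ annihilates $X$. The form $W$ that it induces on $\T/X$ is the Weyl tensor, and $M$ is flat if and only if $W=0$. If $R$ is the curvature of $\nabla$, then $\Rho$ and $R-W$ are equivariant linear functions of $\Ric$. Applying the Bianchi identity to sections of $X$ gives
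\begin{equation}\label{bianchi}
\Omega(a,b)c+\Omega(b,c)a+\Omega(c,a)b=0\quad\text{in }\Hom(X,\T).
\end{equation}

Noncommutativity enters through the following lemma.

\begin{Lemma}\label{noncomm}
Let $V_0$ and $V_1$ be lines, let $V$ be a module, and let $a$ and $b$ range over $\Hom(V_0,V_1)$. An $\mathbb R$-linear map $w$ with values in $\Hom(V_1,V)$ vanishes if $w(a)b=w(b)a$ for all $a,b$. An $\mathbb R$-linear map $w$ with values in $\Hom(V,V_0)$ vanishes if $aw(b)=bw(a)$ for all $a,b$.
\end{Lemma}
\begin{proof}
Identify $V_0$ and $V_1$ with $\HH$. In the first case $w(a)=w(1)a$, so $w(1)(ab-ba)=0$ for all $a,b$, and $w(1)=0$. The second case is the same.
\end{proof}

\subsection{Weights}

A \emph{quaternionic line} in $T_xM$ is a subspace $K=\Hom(X,E_K)$, where $E_K\subset\T/X$ is a line. We write $\Pi\subset\T$ for the preimage of $E_K$, and $Q=T_xM/K=\Hom(X,\T/\Pi)$. Both $K$ and $Q$ have natural conformal structures and orientations. A quaternionic linear map that respects such lines dilates $Q$ and $K$ by factors that we always call $\mu$ and $\kappa$. Its Jacobian is $(\mu\kappa)^4$.

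The unimodular part of the linear structure group is $G_0^1=\mathrm{SL}_2\HH\cdot\mathrm{Sp}(1)$. Given a second quaternionic line $N$, the \emph{boost} that acts by $e^t$ on $K$ and by $e^{-t}$ on $N$ decomposes every tensor into components of integer \emph{weight}. The nonzero elements of $\Hom(E_N,E_K)$ generate the \emph{null rotations towards $K$}. They raise weights by $2$, and those of $\Hom(E_K,E_N)$ lower weights by $2$. Each of them lies in an $\mathfrak{sl}_2\mathbb R$ together with the boost. Hence:
\begin{itemize}
\item a tensor killed by a null rotation towards $K$ has only nonnegative weights, and its weight zero part is invariant under the corresponding $\mathrm{SL}_2\mathbb R$;
\item if $0\neq S\in\Hom(E_K,E_N)$ and $j\leq w$, then $S^j$ is injective on tensors of weight $w$.
\end{itemize}

The possible weights of $W$ are $0$, $\pm2$ and $\pm4$.

\begin{Definition}
The tensor $W$ is \emph{aligned} with $K$ if all its components have positive weight. This does not depend on $N$.
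\end{Definition}

A nonzero $W$ is aligned with at most one line, as we see by taking $N$ to be a second such line. It follows that a nonzero aligned $W$ is not fixed by any boost. By the Hilbert--Mumford criterion over $\mathbb R$ \cite{Kempf}, $W$ is aligned with some line if and only if every homogeneous $G_0^1$-invariant polynomial of positive degree vanishes on it. If $\mathcal I$ is such a polynomial, of degree $r$, then $|\mathcal I(W)|^{4/r}$ is a continuous density on $M$ preserved by all automorphisms.

For a field of quaternionic lines $K$ and a quaternionic connection $\nabla$, let $S_a\in\Hom(E_K,(\T/X)/E_K)$ be given by $S_ae=\nabla_ae \bmod E_K$. Thus $K$ is parallel exactly when $S=0$. A change of connection alters $S_a$ by $\pm(a\bmod K)\Upsilon|_{E_K}$. The restriction $S|_K$ is therefore canonical. When it vanishes, so is the class of $S$ modulo these changes, which we call the \emph{shear} $\sigma$.

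\subsection{Automorphisms and analytic continuation}

The Lie group $\Aut(M)$ acts freely and properly on the Cartan bundle \cite{Kobayashi}. So, if $f_k$ is a sequence of automorphisms and $(Df_k)^{\pm1}$ and $f_k^*\nabla-\nabla$ are bounded along some sequence of points, then a subsequence of $f_k$ converges. We write $f_k\to\infty$ if no subsequence converges.

By analyticity, a local infinitesimal automorphism extends over any simply connected open set containing its connected domain \cite{Amores}. Likewise, a locally defined parallel subbundle of $\T$ extends to the universal cover $\widetilde M$.

\section{Some tools for working with invariant volumes}\label{tools}

Throughout this section, we assume that $\Aut(M)$ is noncompact.

\subsection{Invariant volumes of finite mass}

\begin{Proposition}\label{finite}
Let $U\subseteq M$ be a nonempty invariant open set with an invariant, positive, analytic density $v$ of finite mass, and let $\nabla$ be the connection that preserves $v$. Then one of the following holds:
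\begin{enumerate}
\item[\rm(i)] some component of $U$ is locally symmetric, with curvature fixed by a boost;
\item[\rm(ii)] a dense open subset of $U$ carries a $\nabla$-parallel field of quaternionic lines with which $W$ is aligned.
\end{enumerate}
\end{Proposition}

\begin{proof}
Fix $f_k\to\infty$, and a quaternion-Hermitian metric $h$ on $U$ with volume density $v$. The singular values of $Df_k$ are $s_k\geq1$ and $s_k^{-1}$, each with multiplicity four. Since $f_k$ preserves $\nabla$, properness shows that
\begin{equation}\label{large}
s_k\to\infty\ \text{ uniformly on }C\cap f_k^{-1}(C),\ \text{ for every compact }C\subset U.
\end{equation}

\emph{Step 1: stabilizers.} Let $L_x<G_0^1$ be the algebraic group that fixes $R$ and all its covariant derivatives at $x$. The tensor $\nabla R$ has only odd weights, so it vanishes wherever $L_x$ contains a boost. If that happens on a set of positive measure, then (i) holds by analyticity. Assume that it does not.

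For almost every $x$, the group $L_x$ is then a compact extension of its unipotent radical. If the radical is trivial, $L_x$ preserves an inner product. Otherwise the radical consists of null rotations towards a single line $K_x$, and $L_x$ preserves a norm on $K_x$. Orbit spaces of real algebraic actions admit Borel sections \cite[Chapter 3 and Appendix A]{Zimmer}, so these inner products and norms can be chosen to be Borel and $\Aut(M)$-invariant.

Suppose that $L_x$ is compact on a set $A$ of positive measure, which we may take to be invariant. Choose a compact $C\subset A$ with $v(C)>v(A)/2$ on which the invariant inner product is comparable to $h$. Then $C\cap f_k^{-1}(C)$ is nonempty and $s_k$ is bounded on it, contradicting \eqref{large}. So $K_x$ is defined almost everywhere.

Remove from each component of $U$ a proper analytic subset, so that the Lie algebras $\mathfrak l_x$ form an analytic bundle on which the trace form has locally constant rank. The kernel of this form is the Lie algebra of the unipotent radical. Hence $K$ is now an invariant analytic line field on $U$.

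Every element of $\mathfrak l_x$ generates a local flow that fixes $x$ and preserves $\nabla$ and the quaternionic structure, and so preserves $K$. Thus $S$ is killed by a null rotation $Y$ towards $K$. As $Y$ acts trivially on the target of $S_a$ and has image $K$, we get $S|_K=0$. In other words, $K$ is tangent to a totally geodesic foliation. For $k\in K$, define an endomorphism of $Q$ by
\[
\varsigma(k)n=S_nk=\nabla_nk \bmod K .
\]

\emph{Step 2: $\tr\varsigma=0$.} Let $\theta$ be the unit volume form of $Q$, and let $\Theta$ be that of $K$, extended by orthogonal projection. Put $\alpha(a)=2(\nabla_ah)(e,e)$, where $e$ is a unit vector orthogonal to $K$. For $k\in K$ we have $\nabla_k\theta=\alpha(k)\theta$ and $\iota_k\,d\theta=(\alpha(k)+\tr\varsigma(k))\theta$. It therefore suffices to prove that $d\theta=\alpha\wedge\theta$.

Let $0\leq\chi\leq1$ be a smooth function with compact support in $U$. On a fixed compact subset of $U$, consider the forms
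\[
\omega_k=s_k^{-4}f_k^*(\chi\Theta).
\]
By \eqref{large}, $s_k\to\infty$ uniformly on their supports. Let $K_k$ be the line contracted by $Df_k$, and let $\theta_k$ be the positive unit $4$-form with kernel $K_k$. Let $e_k$ be a unit vector orthogonal to $K_k$, and put $e_k'=s_k^{-1}Df_k(e_k)$. Then $\omega_k=c_k\theta_k+O(s_k^{-2})$, where $c_k$ is the value of $\chi\Theta$ on a positive orthonormal basis of the quaternionic line through $e_k'$. The pullback of a bounded $5$-form is $O(s_k^3)$. Since $f_k$ is affine,
\[
2\,d\log s_k(a)=(\nabla_{Df_k(a)}h)(e_k',e_k')-(\nabla_ah)(e_k,e_k).
\]
The first term is $O(s_k)$ in general and $O(s_k^{-1})$ for $a\in K_k$. It follows that
\[
d\omega_k=2(\nabla h)(e_k,e_k)\wedge c_k\theta_k+O(s_k^{-1}).
\]

The invariant norm on $K$ is comparable to $h$ outside a set of arbitrarily small measure. So $Df_k|_K$ is bounded in measure, while $s_k\to\infty$ in measure. Hence $K_k\to K$ in measure. The same argument for $f_k^{-1}$ shows that $c_k-\chi\circ f_k\to0$ in measure.

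Let $\chi_\infty$ be a weak-$*$ limit of the functions $\chi\circ f_k$. The forms $\omega_k$ and $d\omega_k$ are uniformly bounded, so in the limit we obtain the identity of currents $d(\chi_\infty\theta)=\alpha\wedge\chi_\infty\theta$. Moreover $0\leq\chi_\infty\leq1$ and $\int(1-\chi_\infty)v=\int(1-\chi)v$, which we can make as small as we like. Thus $d\theta=\alpha\wedge\theta$.

\emph{Step 3: $K$ is parallel.} Let $\gamma$ be a geodesic with $\dot\gamma(0)=k\in K$. Vector fields along $\gamma$ that come from varying it through geodesics tangent to $K$ satisfy $\dot J\equiv\varsigma(\dot\gamma)J$ modulo $K$. They also satisfy $\ddot J\equiv0$ modulo $K$, because $R$ has no components of negative weight. In a parallel frame of $Q$, the solution operator is therefore $1+t\varsigma(k)$. By Step 2 its determinant is $1$, so $\varsigma(k)$ is nilpotent for every $k$. If $S_n\neq0$, however, then $k=S_n^{-1}n$ satisfies $\varsigma(k)n=n$. Hence $S=0$.

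\emph{Step 4: $W$ is aligned.} Choose a complementary line $N$, and let $R_0$ be the weight zero part of $R$. The endomorphisms $R_0(a,b)$ preserve $K$ by Step 3. Since $R_0$ is $\mathrm{SL}_2\mathbb R$-invariant, they preserve every $\mathrm{SL}_2\mathbb R$-translate of $K$. Writing $T_xM=K\otimes\mathbb R^2$, they therefore have the form $\varphi\otimes\mathrm{id}$. In particular they have weight zero, so $R_0(K,K)=R_0(N,N)=0$. They are trace-free because $v$ is parallel, and hence trace-free on $K$.

The first Bianchi identity now gives
\[
R_0(k',n)k=R_0(k,n)k'\qquad(k,k'\in K,\ n\in N).
\]
Taking the trace in $k'$ shows that the weight zero part of $\Ric$ vanishes. Hence $R_0$ equals the weight zero part of $W$, and $R_0(k,n)$ acts on $K$ through an endomorphism of $E_K$. By the displayed identity and Lemma~\ref{noncomm}, $R_0=0$. Since $W$ has no negative weights, it is aligned with $K$.
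\end{proof}

\subsection{Weyl tensors that are not aligned}

\begin{Proposition}\label{symmetric}
Suppose that $\mathcal I(W)\not\equiv0$ for some homogeneous invariant polynomial $\mathcal I$ of degree $r>0$. Then $\mathcal I(W)$ vanishes nowhere, and the connection that preserves $v=|\mathcal I(W)|^{4/r}$ is locally symmetric.
\end{Proposition}

\begin{proof}
Apply Proposition~\ref{finite} to $U=\{\mathcal I(W)\neq0\}$. Alternative (ii) is impossible, so some component $U'$ satisfies (i). Suppose that $U'\neq M$. Choose a ball $O$ about a boundary point of $U'$, and a component $U''$ of $U'\cap O$. Then $U''$ has a boundary point $p\in O$, and $v$ vanishes at $p$.

Let $\mathfrak g$ be the Lie algebra of infinitesimal automorphisms on $O$. It preserves $v$. By analytic continuation, it is transitive on $U''$ and contains a field $Y$ that vanishes at a chosen point $x\in U''$ and generates a boost there. For $y\in U''$, let $\omega_y\in\Lambda^8\mathfrak g^*$ be the pullback of $v_y$ under evaluation at $y$. The fields of $\mathfrak g$ are bounded near $p$, so $\omega_y\to0$ as $y\to p$.

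The operator $\ad Y$ is diagonalizable with integer eigenvalues. Its eigenspaces with nonzero eigenvalue generate an ideal $\mathfrak m$. This ideal is transitive at $x$, hence everywhere on $U''$. Let $\widehat G$ be the connected complex algebraic group generated by the torus $\exp(\mathbb C\ad Y)$ and the unipotent groups $\exp(\mathbb C\ad Y')$, with $Y'$ in those eigenspaces. Its Lie algebra is the complexification of $\ad(\mathfrak m+\mathbb RY)$, and all the $\omega_y$ lie in the orbit $\widehat G\omega_x$.

A boost fixes no nonzero tangent vector. So an element of $\mathfrak g$ that commutes with $Y$ vanishes at $x$, and therefore annihilates $\omega_x$. Thus $\omega_x$ is fixed by the centralizer of $\exp(\mathbb C\ad Y)$ in $\widehat G$, which is connected and contains a maximal torus.

A vector fixed by a maximal torus of a connected linear algebraic group has closed orbit \cite[Section 2.13]{Steinberg}. Indeed, its orbit under a Borel subgroup is an orbit of a unipotent group, hence closed, and the flag variety is complete. Since $\omega_x\neq0$, this contradicts $\omega_y\to0$.
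\end{proof}

\subsection{Weyl tensors that are aligned everywhere}

\begin{Proposition}\label{parallel}
Suppose that $W$ is aligned with some line at every point. Then $\T$ contains an $\Aut(M)$-invariant parallel line $\ell$ such that, wherever $\ell\neq X$, the tensor $W$ is aligned with the line $K$ defined by $\Pi=X\oplus\ell$.
\end{Proposition}

\begin{proof}
Where $W\neq0$, the line $K$ with which it is aligned is unique, and so continuous. Let $w\in\{2,4\}$ be the least weight that occurs anywhere, and let $U_1$ be the invariant open set on which the component $W_w$ is nonzero. There $K$ solves the analytic equation $W_{w-2}=0$. The linearization of this equation is $S\mapsto S\cdot W_w$, which is injective, so $K$ is analytic on $U_1$.

Fix a smooth quaternionic connection and a Hermitian metric on all of $M$. We claim that
\begin{equation}\label{glaeser}
|S|^w\,|W_w|\leq C\quad\text{on }U_1 .
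\end{equation}
Take a geodesic from $x\in U_1$ with unit initial velocity $a$, and use a parallel frame along it, with $N=K_x^\perp$. In this frame $W(t)=n(t)\widetilde W(t)$. Here $\widetilde W(t)$ has only weights $\geq w$ with respect to $K_x$, and $n(t)=\exp(tS_a+O(t^2))$ is a null rotation towards $N$. The component of $W(t)$ of weight $-w$ is then $t^wS_a^w\cdot W_w/w!+O(t^{w+1})$. The $w$-th derivatives of $W$ are bounded on $M$, and $S_a^w$ is injective in weight $w$ if $S_a\neq0$. By homogeneity and compactness of unit spheres, this gives \eqref{glaeser}.

Under an automorphism, $|W_w|$, $|S|_K|$ and $|\sigma|$ transform by the factors $\mu^{1+w/2}\kappa^{1-w/2}$, $\mu^{-1}\kappa^2$ and $\kappa$, respectively. Hence a positive power of $|W_w|^3\,|S|_K|^w$ is an invariant density on $U_1$, and it is bounded by \eqref{glaeser}.

If $S|_K\not\equiv0$, apply Proposition~\ref{finite} to the set where this density is positive. Alternative (i) is impossible, because $W$ is nonzero and aligned. Alternative (ii) would make $K$ parallel for a quaternionic connection, and so give $S|_K=0$. Thus $S|_K\equiv0$. The same argument with $|W_w|\,|\sigma|^w$ shows that $\sigma\equiv0$.

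These two facts say that on $U_1$ there is a unique complement $\ell$ to $X$ in $\Pi$ with $\nabla^\T\ell\subseteq\Pi$. Let $A_a\in\Hom(\ell,X)$ be the derivative of $\ell$ in the direction $a$. Modulo $\Pi$,
\[
\Omega(a,b)|_\ell\equiv aA_b-bA_a .
\]
The left side is given by components of $W$ of weight at most zero, so it vanishes. Taking $a\in K$ and $b\notin K$ gives $A|_K=0$, and Lemma~\ref{noncomm} then gives $A=0$. Hence $\ell$ is parallel.

Extend $\ell$ from a small ball to $\widetilde M$. It equals $X$ only at isolated points, and elsewhere $W$ is aligned with the corresponding line by analyticity. This property determines $\Pi$ wherever $W\neq0$, and then $\ell$ is determined by $\nabla^\T\ell\subseteq\Pi$. So $\ell$ is preserved by all deck transformations and all lifts of automorphisms.
\end{proof}

\section{Geometries whose holonomy fixes a point}\label{line}

In this section, $\ell$ is a parallel line with the properties in Proposition~\ref{parallel}. We put $\T'=\T/\ell$, and we write $\Omega'$ for the curvature of $\ell\oplus\T'$.

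\subsection{The transverse geometry}

\begin{Lemma}\label{basic}
We have $\ell\neq X$ everywhere, and $\iota_K\Omega'=0$. If $\Omega'\equiv0$, then $\iota_K\Omega=0$.
\end{Lemma}

\begin{proof}
We work first where $\ell\neq X$. Let $k\in K$. Since $\Omega(a,b)k$ takes values in $\ell$, identity \eqref{bianchi} gives $\Omega(k,a)b\equiv\Omega(k,b)a$ modulo $\ell$. Both sides vanish if $a$ or $b$ lies in $K$, so Lemma~\ref{noncomm} shows that $\Omega(k,\cdot)$ acts trivially on $\T'$. It acts trivially on $\ell\cong E_K$ because $W$ is aligned. If $\Omega'\equiv0$, then $\Omega(a,b)k=0$, and the same argument works without reducing modulo $\ell$.

Let $\Omega^\flat$ be $\Omega'$ if that is not identically zero, and $\Omega$ otherwise. This is a nonzero, analytic, covariantly closed $2$-form with $\iota_K\Omega^\flat=0$. Suppose that $\ell=X$ at $p$. The exponential rays from $p$ develop into projective lines through $\ell_p$, so they are tangent to $K$. If $J_1$ and $J_2$ are variation fields of such rays, closedness shows that $\Omega^\flat(J_1,J_2)$ is parallel along each ray. It vanishes at $p$, so $\Omega^\flat$ vanishes near $p$. This is a contradiction.
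\end{proof}

Thus $K$ is defined on all of $M$. Since $\nabla^\T_k\Pi\subseteq\Pi$ for $k\in K$, and $K$ is parallel for any connection whose complement $E$ contains $\ell$, it is tangent to an analytic foliation $\mathcal F$. Put $X'=\Pi/\ell$, so that
\[
K=\Hom(X',\ell),\qquad Q=\Hom(X',\T'/X').
\]
The line $X'$ is parallel along the leaves, so $K$ and $Q$ have parallel transports along paths in the leaves.

Let $B'\to M$ be the principal bundle of unimodular frames of $\ell\oplus\T'$ adapted to $X'$, taken modulo sign. The connection form $\omega'$ on $B'$ takes values in the Lie algebra $\mathfrak g'$ of trace-free elements of $\mathfrak{gl}_1\HH\oplus\mathfrak{gl}_2\HH$. It is onto at every point, and its kernel is a foliation $\mathcal F'$ that lifts $\mathcal F$. By Lemma~\ref{basic}, $\omega'$ is basic for $\mathcal F'$. The local leaf spaces of $\mathcal F$ therefore carry analytic Cartan geometries modelled on $\HP^1$.

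We choose a \emph{gauge}: smooth norms on $K$ and $Q$ in their conformal classes, and a smooth complement $\lambda$ to $X'$ in $\T'$. This is a reduction of $B'$ to a maximal compact subgroup. It induces a norm on $\ell$.

\begin{Definition}
An \emph{arrow} from $x$ to $y$ is an isomorphism $B'_x\to B'_y$ obtained by applying an automorphism and then transporting along a path in a leaf. A \emph{leaf arrow} is one given by transport alone.
\end{Definition}

Arrows can be composed and inverted, and each extends to a germ of an isomorphism of the transverse geometry. An arrow $g$ dilates $Q$, $K$ and $\ell$ by factors $\mu(g)$, $\kappa(g)$ and $\varepsilon(g)$. Unimodularity gives
\begin{equation}\label{unimod}
\kappa=\varepsilon^{3/2}\mu^{1/2}.
\end{equation}
In the affine charts complementary to $\lambda$, the arrow acts on $\mathbb P(\T')$ by a M\"obius map
\[
m(u)=Au(1+Zu)^{-1},\qquad |m'(u)|=\mu\,|1+Zu|^{-2}.
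\]
This defines $Z(g)$. For an automorphism $f$, we write $\mu(f,x)$, $\kappa(f,x)$ and $Z(f,x)$ for the quantities attached to $f$ at $x$.

\begin{Lemma}\label{dichotomy}
For a suitable gauge, one of the following holds on the set of all arrows:
\begin{enumerate}
\item[\rm(I)] $\mu^{\pm1}$ and $Z$ are bounded;
\item[\rm(II)] $\mathcal F$ has an $\Aut(M)$-invariant transverse similarity structure, $Z=0$, and $\kappa=\mu^\beta$ for a constant $\beta\geq3$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that (I) fails. Passing to inverses if necessary, we find arrows $g_k$ for which $\mu_k$ is bounded and either $\mu_k\to0$ or $|Z_k|\to\infty$. We may assume that their endpoints converge, and that there is a fixed open set of small $\xi\in\HH$ with $\operatorname{Re}(Z_k\xi)\geq0$ for all $k$. For these $\xi$ we have $|m_k'(t\xi)|\leq\mu_k/(1+t^2|Z_k\xi|^2)$. Hence the path $t\mapsto m_k(t\xi)$, $0\leq t\leq1$, has length tending to zero, and $|m_k'(\xi)|\to0$.

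In particular, both $t\xi$ and $m_k(t\xi)$ have antidevelopments in fixed transverse charts. The germ of $g_k$ takes the first to the second for small $t$. Any analytic identity between transverse invariants along these two paths that holds for small $t$ therefore holds up to $t=1$.

Suppose that $\Omega'\not\equiv0$. Let $\tau$ be the part of $\Omega'$ that acts on $\ell\oplus\T'/X'$ or, if that part is identically zero, the remaining part in $\Hom(\T'/X',X')$. The norm of $\tau$ is a transverse invariant that transforms by $\mu^j$, with $j=2$ or $3$. At the end of the antidevelopment of $t\xi$, it is therefore at most $C|m_k'(\xi)|^j$, which tends to zero. So $\tau$ vanishes on an open set, contradicting analyticity.

Thus $\Omega'\equiv0$, and there is a developing submersion $D\colon\widetilde M\to\HP^1$. By Lemma~\ref{basic} and the Bianchi identity, $\Omega$ is a section of $\Lambda^2Q^*\otimes\Hom(Q,K)$ that is parallel along the leaves. Its squared norm transforms by $\mu^6\kappa^{-2}$. An affine chart of $\HP^1$ and a parallel trivialization of $\ell$ express this squared norm locally as an analytic function $T(u)$, which vanishes on no open set. By \eqref{unimod}, $T$ transforms under M\"obius maps as a density of weight five, up to a constant. So on a fixed open set,
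\[
T_0(u)=c_k\,|m_k'(u)|^5\,T_1(m_k(u)),
\]
where $T_0$ and $T_1$ are the local expressions at the two limit points, and $m_k$ tends to a constant map.

Write $m_k=h_k\circ n_k$, where the $n_k$ are convergent rotations of the sphere and the $h_k$ are similarities with ratios $\delta_k\to0$. In the chart given by $\lim n_k$, the density $T_0$ is a limit of multiples of $T_1\circ h_k$. Let $d$ be the order of vanishing of $T_1$ at the limit point. The Taylor polynomial of degree $d$ of $T_1\circ h_k$ has size at least $c\delta_k^d$, while the remainder is $O(\delta_k^{d+1})$. Hence $T_0$ is a nonzero polynomial $p$ in this chart.

By analyticity, the density equals $p\circ D$ on the connected set $\widetilde M\setminus D^{-1}(\infty)$. In the chart $z=1/u$ it becomes $|z|^{-10}p(1/z)$, which is unbounded near $0$. So $D$ omits $\infty$. Deck transformations and lifts of automorphisms preserve the density $p$ up to a constant, so they fix its only pole $\infty$ and act by similarities. We take $\lambda$ to be the parallel line $\infty$, and then $Z=0$.

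Finally, let $d'$ be the degree of $p$. Comparing top degree terms shows that these transformations satisfy $\mu^{6+d'}\kappa^{-2}=1$ with respect to the flat norms on $\widetilde M$. Any norm on $Q$ therefore determines a norm on $K$ for which $\kappa=\mu^\beta$, with $\beta=3+d'/2$.
\end{proof}

\subsection{Leaves along which the transport is unbounded}

For a path $c$ in a leaf, let $\mu_t$ and $\kappa_t$ denote the dilations of the transport along $c|_{[0,t]}$.

\begin{Lemma}\label{ray}
Suppose that $\kappa$ is unbounded on the leaf arrows. Then there is a unit speed ray $c\colon[0,\infty)\to M$ in a leaf along which $\kappa_t$ and $\kappa_t/\mu_t$ grow exponentially. In case {\rm(II)}, it can be taken to be periodic.
\end{Lemma}

\begin{proof}
Fix a complement to $K$ in $TM$, and call arcs tangent to it horizontal. A horizontal arc issuing from the start of a leaf path can be slid along the path through horizontal arcs, each point moving in its own leaf, for as long as the lengths of the arcs stay bounded. These lengths are multiplied pointwise by the values of $\mu$ on the leaf paths traced out.

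If the initial and final arcs have length at most $1$, then the values of $\kappa$ on any two of these leaf paths agree up to a fixed factor. In case (I), this follows from \eqref{unimod}, because the curvature of $\ell$ vanishes on the rectangle swept out. In case (II), it holds because the similarity structure gives a flat connection on the bundle of norms on $Q$. Consequently there is an $r>0$ such that horizontal arcs of length at most $r$ can be slid along every leaf path in case (I), and along every leaf path with all $\mu_t\leq1$ in case (II). Their lengths grow by at most a fixed factor.

\emph{Case} (II). Take a leaf path along which $\mu$ becomes extremely small, and let $t_j$ be the last time at which $\mu_t=2^{-j}$. From time $t_j$ on, the dilation relative to time $t_j$ is at most $1$. By the pigeonhole principle, we can find $j<j'$ with $j'-j$ large and with the points at times $t_j$ and $t_{j'}$ much closer than $r$. The holonomy between these times maps a transverse ball into itself as a contraction. Its fixed point gives a leaf loop with $\mu<1$ and $\kappa=\mu^\beta$. We traverse this loop repeatedly, in the opposite direction.

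\emph{Case} (I). If $\kappa^{\pm1}$ is bounded on the leaf paths starting at a point, then by sliding it is uniformly bounded on those starting nearby. By compactness, some single leaf therefore contains paths with arbitrarily large $\kappa$. Let $\Lambda$ be the closure of this leaf. Sliding short arcs backwards shows that every leaf in $\Lambda$ is dense in $\Lambda$. By compactness again, from any point of $\Lambda$ a leaf path of bounded length comes as close as we require to any other point of $\Lambda$.

Now fix a path in $\Lambda$ with very large $\kappa$, and alternate slid copies of it with these connecting paths. Each round has bounded length and multiplies $\kappa$ by at least $2$, while $\mu_t^{\pm1}$ stays bounded.
\end{proof}

\begin{Proposition}\label{fried}
If $\kappa$ is unbounded on the leaf arrows, then $\Aut(M)$ is compact.
\end{Proposition}

\begin{proof}
Let $c$ be the ray from Lemma~\ref{ray}. In case (II), we allow any point of the periodic ray as starting point, and all constants below are uniform in this choice.

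\emph{Step 1: $K$ is not contracted at $c(0)$.} Define the affine length of a leaf path to be $\int\kappa_t^{-1}|\dot c|\,dt$. The ray $c$ has finite affine length. Along any unit speed leaf path we have $\kappa_t\leq e^{Ct}$, so a path of infinite length has affine length at least $1/C$. An automorphism $f$ takes $c$ to a path of infinite length, and multiplies its affine length by $\kappa(f,c(0))$. Hence there is a $\delta>0$ with
\begin{equation}\label{lower}
\kappa(f,c(0))\geq\delta\qquad\text{for all }f\in\Aut(M).
\end{equation}

\emph{Step 2: the off-diagonal part of $Df$.} Choose a line $\tilde\lambda\subset\T$ that projects onto $\lambda$. The complement $E=\ell\oplus\tilde\lambda$ gives a splitting $TM=K\oplus N$, and a connection $\nabla$ for which $K$ is parallel. Along the leaves, $\nabla$ induces the transports of $K$ and $Q$ used above. For an automorphism $f$, the connections $f^*\nabla$ and $\nabla$ differ by a form $\Upsilon$ that vanishes on $K$ and equals $\pm Z(f,\cdot)$ on $Q$. In both cases of Lemma~\ref{dichotomy}, $\Upsilon$ is bounded independently of $f$.

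Let $\pi\colon TM\to K$ be the projection along $N$, and put $\nu=f^*\pi-\pi$, a section of $\Hom(Q,K)$. In terms of the splitting, the diagonal blocks of $Df$ have norms $\kappa$ and $\mu$, and the off-diagonal block has norm $\kappa|\nu|$. Thus
\begin{equation}\label{blocks}
|Df|\leq C(\kappa+\mu+\kappa|\nu|),\qquad
|(Df)^{-1}|\leq C(\kappa^{-1}+\mu^{-1}+|\nu|\mu^{-1}).
\end{equation}

Let $k\in K$ be a unit vector. The tensor $\nabla\pi$ is bounded and takes values in $\Hom(Q,K)$. So $(f^*\nabla)_k(f^*\pi)=f^*(\nabla_{Df(k)}\pi)$ has norm at most $C\kappa\cdot\mu/\kappa=C\mu$. Replacing $f^*\nabla$ by $\nabla$ changes this by $\pm k\Upsilon$. Therefore
\[
|\nabla_k\nu|\leq C(1+\mu(f,\cdot)).
\]
Parallel sections of $\Hom(Q,K)$ grow along $c$ like $\kappa_t/\mu_t$, whereas $\nu$ is bounded on $M$. Integrating along $c$, we obtain
\begin{equation}\label{nubound}
|\nu(c(0))|\leq C\int_0^\infty\frac{\mu_t}{\kappa_t}\bigl(1+\mu(f,c(t))\bigr)\,dt\leq C\Bigl(1+\sup_t\mu(f,c(t))\Bigr).
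\end{equation}

\emph{Step 3: conclusion.} Suppose that $f_k\to\infty$. In case (I), let $z_k=c(0)$. In case (II), start the periodic ray at a point $z_k$ where $\mu(f_k,\cdot)$ is largest. In both cases, \eqref{lower} shows that $\kappa$ and $\mu$ are bounded below at $(f_k,z_k)$, and \eqref{nubound} gives $|\nu|\leq C\mu$ there. By \eqref{blocks}, $(Df_k)^{-1}$ is bounded at these points.

If $\kappa(f_k,z_k)$ were bounded along a subsequence, then $\mu$ and $Df_k$ would be bounded as well, contradicting properness. So $\kappa(f_k,z_k)\to\infty$.

Put $g_k=f_k^{-1}$ and $y_k=f_k(z_k)$, and assume that $y_k\to y$. Then $|Dg_k|$ is bounded at $y_k$, and $\kappa(g_k,y_k)\to0$. Since $g_k^*\nabla-\nabla$ is uniformly bounded, both $\log|Dg_k|$ and $\log\kappa(g_k,\cdot)$ vary along unit speed paths at rate at most $C(1+|Dg_k|)$. It follows that $\kappa(g_k,\cdot)\to0$ uniformly on a fixed ball about $y$. This ball contains some $y_j$. But \eqref{lower} gives
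\[
\kappa(g_k,y_j)=\frac{\kappa(g_kf_j,z_j)}{\kappa(f_j,z_j)}\geq\frac{\delta}{\kappa(f_j,z_j)}
\]
for all $k$, a contradiction.
\end{proof}

\subsection{Existence of invariant norms}

The next lemma turns bounds into smooth invariant objects, in the spirit of Molino's theory \cite{Molino}.

\begin{Lemma}\label{average}
Let $\mathcal G$ be either the set of leaf arrows or the set of all arrows. If $\mu^{\pm1}$, $\kappa^{\pm1}$ and $Z$ are bounded on $\mathcal G$, then $K$ and $Q$ have smooth $\mathcal G$-invariant norms in their conformal classes.
\end{Lemma}

\begin{proof}
By hypothesis, the $\mathcal G$-saturation of a relatively compact subset of $B'$ is relatively compact. We can therefore choose saturated open sets $O_0\Subset O_1\Subset O_2\Subset B'$, with $O_0$ meeting every fiber.

Choose vector fields $Y_\xi$ on $B'$, linear in $\xi\in\mathfrak g'$, with $\omega'(Y_\xi)=\xi$. Let $\Phi_\xi^t$ be their flows. These preserve $\mathcal F'$, because $\omega'$ is basic. Take a bump function $\phi\geq0$ on $\mathfrak g'$ with $\phi(0)>0$. Make its support so small that, for $\xi$ in it and $|t|\leq1$, the map $\Phi^t_\xi$ is defined on $\overline{O_2}$, takes $O_1$ into $O_2$, takes $\overline{O_0}$ into $O_1$, and moves points only within foliation charts. On $O_1$, define
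\[
\psi(b)=\int_{\mathfrak g'}\mathbf 1_{O_0}\bigl(\Phi^1_\xi(b)\bigr)\,\phi(\xi)\,d\xi .
\]
This function has compact support in $O_1$, and we extend it by zero. It is constant on the leaves of $\mathcal F'$. It is smooth, because in a local leaf space of $\mathcal F'$ the map $\xi\mapsto\Phi_\xi^1(b)$ is the exponential map of a parallelism, so that $\psi$ is given by a smooth kernel.

Suppose that $\mathcal G$ contains the automorphisms, and let $f$ be one. Then $f_*Y_\xi-Y_\xi$ is tangent to $\mathcal F'$, so the path $t\mapsto\Phi_\xi^{-t}f\Phi_\xi^t(b)$ lies in a leaf. Hence $f\Phi^1_\xi(b)$ and $\Phi_\xi^1f(b)$ lie in the same leaf, and $\psi\circ f=\psi$.

Each frame $b\in B'_x$ defines norms $|\cdot|_b$ on $K_x$ and $Q_x$. Their averages over the fiber, with respect to $\psi$ times left Haar measure, are the required norms.
\end{proof}

\begin{Proposition}\label{norms}
If $\Aut(M)$ is noncompact, then $K$ and $Q$ have smooth norms that are invariant under all arrows.
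\end{Proposition}

\begin{proof}
By Proposition~\ref{fried}, $\kappa$ is bounded on the leaf arrows. So is $\kappa^{-1}$, by reversing paths. Lemmas~\ref{dichotomy} and~\ref{average} then give norms that are parallel along the leaves. We use these as our gauge, keeping the relation $\kappa=\mu^\beta$ in case (II).

It remains to bound $\mu^{\pm1}$ and $\kappa^{\pm1}$ for automorphisms, since Lemma~\ref{average} will then apply to all arrows. Note that each automorphism $f$ has Jacobian $(\mu\kappa)^4=1$ at some point, because $M$ is closed and connected.

In case (I), let $\eta$ be the $1$-form by which the norm on $\ell$ fails to be parallel. It vanishes on $K$, so $|f^*\eta|\leq C\mu(f,\cdot)$, which is bounded. Since $d\log\varepsilon(f,\cdot)=\pm(f^*\eta-\eta)$, the oscillation of $\log\varepsilon(f,\cdot)$ on $M$ is bounded independently of $f$. By \eqref{unimod}, the same is true of $\log\kappa(f,\cdot)$. The point with Jacobian $1$ then bounds $\kappa^{\pm1}$.

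In case (II), let $\eta$ be the $1$-form by which the norm on $Q$ fails to be parallel for the transverse similarity structure. It again vanishes on $K$. The same identity gives $|d\log\mu(f,\cdot)|\leq C(1+\mu)$, and hence
\[
|d\log(1+\mu^{-1})|\leq C .
\]
At a point with Jacobian $1$ we have $\mu=1$. So $\mu^{-1}$ is bounded on $M$, independently of $f$. Applying this to $f^{-1}$ bounds $\mu$, and hence $\kappa^{\pm1}$.
\end{proof}

\section{Applications}\label{applications}

\subsection{General result}

\begin{Theorem}\label{general}
Let $M$ be a closed, non-flat quaternionic manifold of dimension $8$ with noncompact automorphism group. Then one of the following holds:
\begin{enumerate}
\item[\rm(i)] $\Aut(M)$ preserves a smooth positive density whose quaternionic connection is locally symmetric;
\item[\rm(ii)] $\T$ contains an invariant parallel line $\ell$ that is nowhere equal to $X$. The associated bundles $K$ and $Q$ have smooth invariant norms that are parallel along the foliation tangent to $K$.
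\end{enumerate}
\end{Theorem}

\begin{proof}
If some homogeneous invariant polynomial of positive degree is nonzero on $W$ at some point, then (i) holds by Proposition~\ref{symmetric}. Otherwise $W$ is aligned with some line at every point, and (ii) follows from Proposition~\ref{parallel}, Lemma~\ref{basic} and Proposition~\ref{norms}.
\end{proof}

\subsection{Proofs of Theorems \ref{thmA} and \ref{thmB}}

Theorem~\ref{thmB} is a consequence of Theorem~\ref{general}. Indeed, a parallel line in $\T$ is a point of $\HP^2$ fixed by the holonomy, and a norm on $Q$ that is parallel along the leaves makes the foliation Riemannian.

For Theorem~\ref{thmA}, suppose that $M$ is not flat. If $\Aut(M)$ is compact, then averaging gives an invariant density. If it is noncompact, then Theorem~\ref{general} gives either an invariant density directly, or invariant norms on $K$ and $TM/K$, which together define one. This proves the first assertion.

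If $M$ is flat and $\pi_1(M)$ is finite, then $\widetilde M$ is closed. The developing map $\widetilde M\to\HP^2$ is therefore a covering, and hence an isomorphism. A self-map of $\HP^2$ that acts on $H^4$ by $d$ has Lefschetz number $1+d+d^2\neq0$, so it has a fixed point. There are thus no nontrivial deck transformations, and $M\cong\HP^2$. \qed

\subsection{Proof of Theorem \ref{thmC}}\label{proofC}

Use coordinates $(u,v,w)\in\HH\times\HH\times\HH^{m-2}$. The constant $\HH$-valued $2$-forms in $u$ form a space of real dimension $24$, and the constant $\HH$-valued $3$-forms a space of dimension $16$. So there is such a $2$-form $F\neq0$ with $F\wedge du=0$.

Choose a $1$-form $a$ in $u$, with linear coefficients, such that $da=F$. Then $a\wedge du$ is closed, so there is a $1$-form $b$ in $u$, with quadratic coefficients, such that $db=-a\wedge du$. The coframe
\[
(\theta_1,\theta_2,\theta_3)=(du,\ dv+b,\ dw)
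\]
makes each tangent space a right $\HH$-module, and it satisfies $d\theta_2=-a\wedge\theta_1$. The $\mathfrak{gl}_m\HH$-connection whose only nonzero entry is $a$, in position $(2,1)$, is therefore torsion-free. Its curvature has the single entry $F$. This curvature is nowhere zero and has zero Ricci contraction, so the Weyl tensor vanishes nowhere.

For $s,t>0$, the map $\delta_{s,t}(u,v,w)=(su,s^3v,tw)$ multiplies $\theta_1$, $\theta_2$ and $\theta_3$ by $s$, $s^3$ and $t$, respectively, so it is an automorphism. The quotient of $\HH^m\setminus\{0\}$ by the group generated by $\delta_{1/2,1/2}$ is diffeomorphic to $S^1\times S^{4m-1}$. The maps $\delta_{1,t}$ descend to this quotient and fix the points with $w=0$, where they have Jacobian $t^{4(m-2)}$. For $m\geq3$, they therefore preserve no positive density. \qed

\end{document}
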